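\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LB}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Real nef isotropic classes]{Real nef isotropic classes on
holomorphic symplectic manifolds of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

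\begin{abstract}
By theorems of Markman and Matsushita, a primitive nef isotropic integral class
on a manifold of $K3^{[n]}$-type induces a Lagrangian fibration over $\PP^n$.
We drop the integrality assumption and decide, for every nef isotropic real
class $\alpha$, whether it contains more than one closed positive current.
Let $I$ be the smallest primitive sublattice whose real span contains $\alpha$.
The current is unique if $I$ is not isotropic. It is not unique if $I$ is
isotropic of rank at most two. When $I$ is isotropic of rank three we find all
the currents in $\alpha$. They are given by convex functions on a simplex
$\PP^n/(U(m_0)\times\dots\times U(m_k))$, whose dimension $k$ we compute from
$I$. It vanishes for two infinite series of lattices and for three sporadic ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of {\em $K3^{[n]}$-type}, that is, a
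deformation of the Hilbert scheme of $n\geq 2$ points on a $K3$ surface. We write
$(\bullet,\bullet)$ for its Beauville--Bogomolov--Fujiki pairing and $\mu_X$ for
the probability measure defined by its holomorphic volume form. Markman proved
that a nef line bundle with primitive isotropic first Chern class has $n+1$
independent sections, which define a Lagrangian fibration $X\to\PP^n$
\cite[Theorem 1.3]{M1}. He assumed that $X$ is non-special, and Matsushita removed
that assumption \cite{Ma}. We ask what becomes of this theorem when the class is
not integral.

For $\alpha\in H^{1,1}(X,\RR)$, the role of the linear system is played by the set
$|\alpha|$ of closed positive $(1,1)$-currents in $\alpha$. We write its members as
$\theta+dd^cu$, with $\theta$ a fixed smooth form, and call $u$ a {\em potential}.
The class is {\em rigid} if $|\alpha|$ is a single current. In Markman's case,
$|\alpha|$ consists of the pull-backs of the currents in the hyperplane class of
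$\PP^n$.

For irrational classes, $\PP^n$ will be replaced by a quotient. Let
$m=(m_0,\dots,m_k)$ be positive integers with sum $n+1$. The quotient
$\PP^n/(U(m_0)\times\dots\times U(m_k))$ is the simplex
$\{z_l\geq 0,\ \sum z_l=1\}\subset\RR^{k+1}$. The Fubini--Study volume induces on it
the probability measure $\nu_m$ with density proportional to $\prod z_l^{m_l-1}$.

Set $\one:=(1,\dots,1)$. A function $F:\RR^{k+1}\to\RR$ is {\em admissible} if it is
convex, non-decreasing in each variable, and $F(u+c\one)=F(u)+c$ for all $c\in\RR$.
Such an $F$ is a supremum of convex combinations of the coordinates plus constants.
Hence $F(u_0,\dots,u_k)$ is a potential of a current in $|\alpha|$ whenever the
$u_l$ are.

\begin{defi}\label{def-frame}
Potentials $u_0,\dots,u_k$ of currents in $|\alpha|$ form a {\em frame of type $m$}
if the following holds for some $c>0$. Set $p_0:=1$, $p_{k+1}:=0$, and
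$p_l:=c(u_l-u_{l-1})$ for $1\leq l\leq k$. Then the almost everywhere defined map
\[
\pi:=(p_0-p_1,\ p_1-p_2,\ \dots,\ p_k-p_{k+1}):X\to\RR^{k+1}
\]
satisfies $\pi_*\mu_X=\nu_m$. The frame is {\em complete} if
\[
|\alpha|=\{\theta+dd^cF(u_0,\dots,u_k)\ :\ F\ \mbox{admissible}\}.
\]
\end{defi}

The number $k$ will be read off from a lattice. The $K3^{[n]}$-lattice
$\Lambda:=H^2(X,\ZZ)$ is the orthogonal complement of a primitive vector $v$ of
square $2n-2$ in the Mukai lattice $\tL$, by an embedding which is canonical up to
$O(\tL)$ \cite[Theorem 2.2]{M1}. A maximal isotropic sublattice $I\subset\Lambda$ has
rank $3$, and $I^\perp_{\tL}/I$ is the even unimodular lattice $\Lambda_{1,17}$ of
signature $(1,17)$. The {\em monodromy invariant} of $I$ is the
$O(\Lambda_{1,17})$-orbit of the image of $v$.

Let $\ZZ^{2,18}$ have the orthogonal basis $h,h',e_1,\dots,e_{18}$, with
$h^2=h'^2=1$ and $e_j^2=-1$. The vector $\xi:=3h-3h'-\sum e_j$ is primitive,
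isotropic and characteristic, so $\xi^\perp/\ZZ\xi\cong\Lambda_{1,17}$. Call a vector
$w=Ah+A'h'+\sum b_je_j$ of $\xi^\perp$ {\em reduced} if
\begin{equation}\label{eq-reduced}
b_1\leq\dots\leq b_{18},\qquad A+b_1+b_2+b_3\geq0,\qquad A'-b_{16}-b_{17}-b_{18}\geq0.
\end{equation}
The monodromy invariant of $I$ has a reduced representative $w$
(Lemma \ref{lem-reduced}). Set
\begin{equation}\label{eq-k}
\begin{gathered}
a_-:=\max\Big\{-\frac A3,\ -\frac{A+b_1}2\Big\},\qquad
a_+:=\min\Big\{\frac{A'}3,\ \frac{A'-b_{18}}2\Big\},\\
k(I):=\lfloor a_+\rfloor-\lceil a_-\rceil .
\end{gathered}
\end{equation}
Proposition \ref{prop-basis} and formula \eqref{eq-mult} attach to $w$ a sequence
$m(I)$ of $k(I)+1$ positive integers with sum $n+1$.

Denote by $I(\alpha)$ the smallest primitive sublattice of $\Lambda$ whose real span
contains $\alpha$. Markman's theorem concerns the case where $I(\alpha)$ has rank one.

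\begin{thm}\label{thm-main}
Let $X$ be a manifold of $K3^{[n]}$-type, $n\geq2$, and let
$\alpha\in H^{1,1}(X,\RR)$ be a non-zero nef class with $(\alpha,\alpha)=0$.
\begin{enumerate}
\item\label{main-1} If $I(\alpha)$ is not isotropic, then $\alpha$ is rigid.
\item\label{main-2} If $I(\alpha)$ is isotropic of rank $3$, then $\alpha$ has a
complete frame of type $m(I(\alpha))$.
\item\label{main-3} If $I(\alpha)$ is isotropic of rank at most $2$, then $\alpha$ has
a frame of type $m(I)$ for every maximal isotropic $I\supset I(\alpha)$. One can choose
$I$ with $k(I)\geq2$, and with $k(I)=n$ if $n-1$ is square-free.
\end{enumerate}
\end{thm}

Theorem \ref{thm-main} is proven in section \ref{sec-proof}. The argument for part
(\ref{main-2}) has three ingredients.
\begin{enumerate}
\item For each monodromy invariant we construct a degenerating family of Lagrangian
fibrations $M_t\to\PP^n$, and we compute the limit of their rescaled systems of
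currents (section \ref{sec-degeneration}).
\item The monodromy orbit of $(X,\alpha)$ accumulates at every $M_t$, and the orbits
of the $M_t$ accumulate at $(X,\alpha)$ as $t\to0$ (section \ref{sec-density}).
\item The joint distributions of potentials persist in a limit
(Lemma \ref{lem-semicontinuity}). The two accumulations thus bound $|\alpha|$ from
above and from below by the same model.
\end{enumerate}

The rigid cases can be listed. Write a reduced vector with $b_3=\dots=b_{16}=0$ as the
pair of triples $(A;-b_1,-b_2)$, $(A';b_{18},b_{17})$. Set
$\Sigma_{2a+1}:=(a;a-1,0)$ for $a\geq1$, and $\Sigma_{2a}:=(a;a-1,1)$ for $a\geq2$.

\begin{cor}\label{cor-rigid}
The class $\alpha$ of Theorem \ref{thm-main} is rigid if and only if either $I(\alpha)$
is not isotropic, or $I(\alpha)$ is isotropic of rank $3$ and its monodromy invariant
is represented by one of the following:
\[
\begin{array}{lll}
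\mbox{any } n: & (\Sigma_{n+1},\Sigma_{n+1}), & (\Sigma_{2n},(n;n,0)),\\
n=3: & ((2;0,0),(3;3,0)), & \\
n=5: & ((2;0,0),\Sigma_6), & ((2;0,0),(2;0,0)).
\end{array}
\]
\end{cor}

All monodromy invariants occur. Indeed, on a very general $X$ the K\"ahler cone is the
positive cone, and each maximal isotropic $I$ equals $I(\alpha)$ for exactly one ray
of nef classes (see section \ref{sec-density}).

For integral classes, Bayer and Macr\`i treated moduli spaces of sheaves \cite{BM}.
Semi-ampleness of nef isotropic line bundles has recently been proven for all
deformation types \cite{EM,OA}. Those results do not apply to irrational classes.
Rigid irrational classes on $K3$ surfaces were found by Cantat \cite{Ca} and by Filip
and Tosatti \cite{FT}. Sibony, Soldatenkov and Verbitsky proved rigidity when
$I(\alpha)=\Lambda$, and in some further cases, for all hyperk\"ahler manifolds with
$b_2\geq7$. They asked whether every irrational nef isotropic class is rigid
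\cite{SSV}. Fu and Ouyang gave a non-rigid example on a Kummer surface, as well as
further rigid classes on hyperk\"ahler manifolds \cite{FO}.

Part (\ref{main-1}) of Theorem \ref{thm-main} is obtained by the method of \cite{SSV},
which combines semi-continuity with Ratner's theorem. Our main contribution is part
(\ref{main-2}), together with the resulting classification. The plan of spreading a
property of moduli spaces of torsion sheaves along dense monodromy orbits is taken from
\cite{M1}. The Levi-flat necks of Koike and Uehara \cite{KU} suggested that isotropic
lattices of rank three should matter. Section \ref{sec-degeneration} uses the flops of
Shepherd-Barron \cite{SB}. Piecewise linear data attached to the chamber
\eqref{eq-reduced} appear in \cite{ABE,Od}, and the basis in Proposition
\ref{prop-basis} is an explicit instance of valuative independence (compare \cite{BL}).

\begin{rem}
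Two questions are left open. When $I(\alpha)$ is isotropic of rank $2$, we show that
$\alpha$ is not rigid, but we do not find all of $|\alpha|$. Also, we prove no
continuity of the map $\pi$ in Definition \ref{def-frame}.
\end{rem}

\section{Classification of maximal isotropic sublattices}

\begin{lem}\label{lem-reduced}
Every orbit of vectors of positive square in $\Lambda_{1,17}$ has a reduced
representative.
\end{lem}

\begin{proof}
The inequalities \eqref{eq-reduced} say that $w$ pairs non-negatively with the nineteen
$(-2)$-vectors $e_j-e_{j+1}$, $h-e_1-e_2-e_3$ and $h'+e_{16}+e_{17}+e_{18}$ of
$\xi^\perp$. The vector $w_+$ with $A=A'=46$ and $b_j=2j-19$ has positive square and
pairs positively with all nineteen. Choose $w$ in the orbit with $(w,w_+)$ positive and
minimal. If one of the inequalities failed, the corresponding reflection would give a
smaller positive value.
\end{proof}

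These nineteen vectors are Vinberg's simple roots of $\Lambda_{1,17}$ \cite{Vi}. So the
reduced representative is unique, up to adding a multiple of $\xi$ and up to the
symmetry $h\leftrightarrow h'$, $e_j\mapsto-e_{19-j}$. Neither operation changes the
number $k(I)$ in \eqref{eq-k}.

\begin{lem}\label{lem-triples}
The monodromy invariant of $I$ determines the triple $(\tL,v,I)$ up to isometry.
\end{lem}

\begin{proof}
Write $\tL=(I\oplus I^*)\oplus\Lambda_{1,17}$, with $I^*$ isotropic, and $v=i+w$, with
$i\in I$ and $w\in\Lambda_{1,17}$. Let $d$ be the largest integer dividing $w$. The
Eichler transvection associated to $i'\in I$ and $w'\in\Lambda_{1,17}$ fixes $I$ and
sends $v$ to $v+(w,w')i'$. So only the class of $i$ in $I/dI$ matters. That class has
order $d$, since $v$ is primitive, and $GL(I)$ acts transitively on such classes.
\end{proof}

\begin{lem}\label{lem-extension}
A primitive isotropic sublattice $I_0\subset\Lambda$ of rank at most $2$ lies in a
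maximal isotropic $I$ with $k(I)\geq2$. If $n-1$ is square-free, we may arrange that
$k(I)=n$.
\end{lem}

\begin{proof}
We may assume that $I_0$ has rank $2$. The image of $v$ in
$(I_0)^\perp_{\tL}/I_0\cong U\oplus\Lambda_{1,17}$ is $d$ times a primitive vector of
square $2l$, where $d^2l=n-1$. Primitive vectors of the same square in this lattice are
equivalent, by Eichler's criterion. We may thus take this vector to be the reduced
vector of $\Lambda_{1,17}$ given by
\[
A=0,\quad A'=3(l+1),\quad b_1=\dots=b_8=0,\quad b_9=1,\quad b_{10}=l,\quad
b_{11}=\dots=b_{18}=l+1.
\]
It has square $2l$, and it is primitive because it pairs to $1$ with $e_8-e_9$. Let $I$
be the inverse image of a primitive isotropic line of $U$. Then $I\subset v^\perp$,
$a_-=0$, and $k(I)=a_+=d(l+1)$. This is at least $2$, and it equals $n$ if $d=1$.
\end{proof}

We note for later use that \eqref{eq-reduced} implies
\begin{equation}\label{eq-ends}
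a_-\leq b_3,\qquad b_{16}\leq a_+.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor-rigid}]
By Theorem \ref{thm-main}, it suffices to find the reduced $w$ of square $2n-2$ for
which $[a_-,a_+]$ contains exactly one integer. Adding a multiple of $\xi$, we may
assume that $-1<a_-\leq0\leq a_+<1$. Then $b_3=\dots=b_{16}=0$, by \eqref{eq-ends}. The
triple $(A;r_1,r_2):=(A;-b_1,-b_2)$ satisfies $r_1\geq r_2\geq0$ and $A\geq r_1+r_2$.
The condition $a_->-1$ says that $A\leq2$ or $A-r_1\leq1$. The solutions are $(a;a,0)$,
$\Sigma_b$ and $(2;0,0)$. Their degrees $3A-r_1-r_2$ are $2a$, $b$ and $6$, and their
squares $A^2-r_1^2-r_2^2$ are $0$, $b-2$ and $4$. The same holds for the second triple.
The two degrees are equal, since $(w,\xi)=0$, and the two squares add up to $2n-2$.
This gives the list.
\end{proof}

\section{A degeneration of Lagrangian fibrations for each monodromy invariant}
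\label{sec-degeneration}

Fix a reduced vector $w$ of square $2n-2$.

\subsection{A family of $K3$ surfaces}
Embed an elliptic curve $E$ as a cubic in two copies of $\PP^2$. Let $Y$ be the blow-up
of the first copy at $18$ distinct points of $E$, let $Y'$ be the second copy, and set
$S_0:=Y\cup_EY'$. Then $\operatorname{Pic}Y\oplus\operatorname{Pic}Y'=\ZZ^{2,18}$ and
$\xi=(E,-E)$. The difference of the restrictions to $E$ defines a homomorphism
$\psi:\xi^\perp\to\operatorname{Pic}^0E$. Every homomorphism which is non-zero on the
classes $e_i-e_j$ arises from some choice of embeddings and points. Choose $\psi$ so that
it vanishes on $\xi$ and $w$, but on no class of square $-2$.

The surface $S_0$ is then $d$-semistable and has a line bundle $L_0$ of class $w$. By
Friedman's theorem \cite[Theorem 5.10]{F1}, the smoothing component of its deformation
space is smooth of dimension $20$. The singular fibers lie over a smooth divisor,
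parametrized by $(E,\psi)$, and a disc transverse to that divisor gives a smooth total
space. Since $h^2(\mathcal O_{S_0})=1$, the locus where $L_0$ extends is cut out by one
equation. On the divisor this is the reduced equation $\psi(w)=0$, so the locus is smooth
and transverse to the divisor (see \cite{F2} and \cite[Sec.~4]{AE}).

A general disc in this locus gives a family $\cS\to\Delta$ with central fiber $S_0$, smooth
total space and trivial canonical bundle, and a line bundle $\LB$ extending $L_0$. The
fibers $S_t$, $t\neq0$, are $K3$ surfaces, and all but countably many have Picard number
one. From now on $t$ ranges over the parameters with Picard number one in a fixed sector.
Set
\[
L_t:=\LB|_{S_t},\qquad y:=\log(1/|t|).
\]

We use two standard facts about such a degeneration.
\begin{enumerate}
\item[(K1)] Near a point of $E$ there are coordinates $(x,x',z)$ with $xx'=t$,
$Y=\{x=0\}$ and $Y'=\{x'=0\}$. A generator $\omega_t$ of the relative dualizing sheaf is a
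unit times $\frac{dx}{x}\wedge dz$, and its residue along $E$ is a non-zero holomorphic
$1$-form. Integrating, we see that $\int_{S_t}\omega_t\wedge\bar\omega_t$ is asymptotic to a
positive multiple of $y$. Moreover, for $\mu_{S_t}$ the pair $(-y^{-1}\log|x|,z)$ becomes
uniformly distributed on $[0,1]\times E$ as $t\to0$.
\item[(K2)] The tubes over $1$-cycles of $E$ span a primitive isotropic lattice
$J\subset H^2(S_t,\ZZ)$ of rank $2$. There is an isometry $J^\perp/J\cong\xi^\perp/\ZZ\xi$
sending $c_1(L_t)$ to $w$ \cite[Sec.~3.3]{AE}. By (K1), the periods of $\omega_t$ on $J$ tend
to the periods of a holomorphic $1$-form on $E$.
\end{enumerate}

\subsection{An adapted basis of sections}
Set $\LB_a:=\LB(-aY)$ for $a\in\ZZ$. Its class on $S_0$ is $w+a\xi$. All spaces of sections
over $\cS$ are understood as germs along $S_0$.

The line bundle $L_t$ is ample. Otherwise $L_t^{-1}$ would be ample, and some $\LB_a^{-1}$
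would have a section vanishing identically on neither $Y$ nor $Y'$. Intersecting with $h$
and $h'$ would give $A+3a\leq0$ and $A'-3a\leq0$. But \eqref{eq-reduced} implies $A+A'>0$,
since $w\notin\ZZ\xi$. Consequently $V:=H^0(\cS,\LB)[t^{-1}]$ has dimension $n+1$ over
$\CC\{t\}[t^{-1}]$.

\begin{prop}\label{prop-basis}
There are a basis $s_0,\dots,s_n$ of $V$ and integers $a_0\leq\dots\leq a_n$ with the
following properties.
\begin{enumerate}
\item The set of values of the $a_i$ is $\ZZ\cap[a_-,a_+]$.
\item Each $s_i$ is a section of $\LB_{a_i}$. For each $a$, the $s_i$ with $a_i=a$ restrict
to linearly independent sections of $\LB_a|_E$.
\end{enumerate}
\end{prop}

\begin{proof}
The orders of vanishing along $Y$ and $Y'$ define two $\CC\{t\}$-lattices in $V$. The
elementary divisor theorem gives a basis and integers $a_i$ with
\[
\ord_{Y'}\Big(\sum g_is_i\Big)=\min_i\ord_t g_i,\qquad
\ord_Y\Big(\sum g_is_i\Big)=\min_i(\ord_tg_i+a_i).
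\]
The $s_i$ with $a_i=a$ then form a basis of the complex vector space
\[
Q_a:=H^0(\LB_a)\big/\big[H^0(\LB_a(-Y))+H^0(\LB_a(-Y'))\big].
\]
We must show that $Q_a=0$ for $a\notin[a_-,a_+]$, and that otherwise the restriction
$Q_a\to H^0(E,\LB_a)$ is injective and non-zero.

A $(-1)$-curve in one component meets $E$ once and has normal bundle
$\mathcal O(-1)^{\oplus2}$ in $\cS$. Its flop contracts it in that component, blows up the
corresponding point of the other, and reverses the sign of the degree of $\LB_a$. A flop
changes neither $Q_a$ nor the restriction to the generic point of $E$. We keep the names
$Y$, $Y'$ and $S_0$ after flops.

\underline{Step 1:} The degrees of $\LB_a$ on the nef classes $h$ and $h-e_1$ of $Y$ are
$A+3a$ and $A+b_1+2a$. If $a<a_-$, one of them is negative. Every section then vanishes on
$Y$, and $Q_a=0$. The case $a>a_+$ is the same on $Y'$, after flopping $e_{18}$.

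\underline{Step 2:} Let $a\in[a_-,a_+]$. We make $\LB_a$ nef on $S_0$. Flop all the $e_j$ with
$b_j>a$. With $r^+:=\max(r,0)$, the classes of $\LB_a$ on $Y$ and $Y'$ become
\[
(A+3a)h-\sum(a-b_j)^+e_j,\qquad (A'-3a)h'-\sum(b_j-a)^+e'_j.
\]
Their common degree on $E$ is a concave function of the real variable $a$. It is
non-negative at $a_-$: there at most two multiplicities $(a-b_j)^+$ are non-zero, by
\eqref{eq-ends}, and each is at most $A+3a$. The same holds at $a_+$. So the degree on $E$ is
non-negative on the whole interval.

Write the class on $Y$ as $dh-\sum r_je_j$, with $r_1\geq r_2\geq\dots\geq0$. Suppose that
\begin{equation}\label{eq-standard}
d\geq r_1+r_2+r_3.
\end{equation}
Then the class is a non-negative combination of the nef classes $h$, $h-e_1$, $2h-e_1-e_2$
and of the classes $3h-e_1-\dots-e_i=E+\sum_{j>i}e_j$. It is non-negative on $E$ and on each
$e_j$, so it is nef. The same criterion applies to $Y'$.

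Inequality \eqref{eq-standard} follows from $a\geq a_-$ if $a<b_2$, and from
\eqref{eq-reduced} if $a\geq b_3$. If it fails, then $b_2\leq a<b_3$, and $Y$ is the blow-up
of $\PP^2$ at two points. In that case flop also the line $h-e_1-e_2$. Now $Y=\PP^1\times\PP^1$,
and $\LB_a$ has degrees $d-r_1\geq0$ and $d-r_2\geq0$ on the rulings. So $\LB_a$ is nef on $Y$,
and in particular on $E$. The surface $Y'$ is blown up at one more point, which is distinct
from the others by the choice of $\psi$. Its multiplicity is
\[
r_1+r_2-d=-A-b_1-b_2-a\leq b_3-a.
\]
The three largest multiplicities on $Y'$ are therefore $b_j-a$, $j=16,17,18$, and
\eqref{eq-standard} holds on $Y'$ by \eqref{eq-reduced}. A failure of \eqref{eq-standard} on
$Y'$ is treated symmetrically.

\underline{Step 3:} Let $L$ be the nef line bundle on $S_0$ obtained in Step 2, and let $\delta$
be its degree on $E$. Since $L^2=2n-2>0$, it is big on one component $Z$. Let $Z'$ be the other.
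As $K_Z=-E$, the Kawamata--Viehweg theorem gives $H^i(Z,L(-E))=0$ for $i>0$. Hence every section
of $L|_{Z'}$ extends to $S_0$, and $H^1(S_0,L)=H^1(Z',L)$.

Assume that $\delta=0$. The Hodge index theorem gives $E^2<0$ on $Z$. So $E^2>0$ on $Z'$, and
$L|_{Z'}$ is trivial, again by the Hodge index theorem. In particular $H^1(Z',L)=0$.

Assume that $\delta>0$. A nef line bundle of positive anticanonical degree on an anticanonical
rational surface has no $H^1$ \cite[Theorem III.1]{Ha}, so again $H^1(Z',L)=0$. If $L|_{Z'}$ is
big, then $H^0(Z',L)\to H^0(E,L)$ is surjective. If it is not big, then $L\cdot(L-E)<0$ on $Z'$,
so this map is injective, and $h^0(Z',L)=1+\delta/2$.

In all cases $H^1(S_0,L)=0$, so every section over $S_0$ lifts to $\cS$. The image of $Q_a$ in
$H^0(E,L)$ thus has the positive dimension
\begin{equation}\label{eq-mult}
\begin{cases}
\delta & \mbox{if $L$ is big on both components,}\\
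1+\delta/2 & \mbox{otherwise.}
\end{cases}
\end{equation}
Finally, let $s\in H^0(\LB_a)$ vanish on $E$. The section over $S_0$ which equals $s$ on $Y$ and
$0$ on $Y'$ lifts to a section $s'$ over $\cS$. Then $s'$ vanishes on $Y'$ and $s-s'$ vanishes on
$Y$. So $s$ is zero in $Q_a$.
\end{proof}

The indices $0,\dots,n$ fall into $k+1$ {\em blocks} according to the value of $a_i$, where $k$ is
given by \eqref{eq-k}. Let $m=(m_0,\dots,m_k)$ be the sizes of the blocks. They are the numbers
\eqref{eq-mult}. This is the sequence $m(I)$ of the introduction, when $w$ represents the
monodromy invariant of $I$.

\begin{example}
Let $n=2$. The vector in the proof of Lemma \ref{lem-extension}, with $l=1$, has type $(1,1,1)$.
The vector $4h'+e_8+\dots+e_{17}+2e_{18}$ has type $(1,2)$. The vector $h+h'$ has type $(3)$.
\end{example}

\subsection{The limit of the systems of currents}
Let $M_t$ be the moduli space of stable sheaves on $S_t$ with Mukai vector $(0,c_1(L_t),1)$. It is
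of $K3^{[n]}$-type, and $H^2(M_t,\ZZ)$ is the orthogonal complement of that vector in
$H^*(S_t,\ZZ)$. The support morphism $M_t\to\PP H^0(S_t,L_t)=\PP^n$ is a Lagrangian fibration, and
the hyperplane class pulls back to $e:=(0,0,1)$ \cite[Example 3.1]{M1}. We give the curve
$\sum\zeta_is_i=0$ the homogeneous coordinates $\zeta_i$.

The general such curve $C$ is smooth of genus $n$, and $n$ general points of $S_t$ lie on exactly
one. Sending the points to their divisor class on $C$ defines a birational map
$S_t^{[n]}\dashrightarrow M_t$, which preserves the holomorphic volume forms up to a constant. A
$\mu_{M_t}$-random point of $M_t$ is therefore given by $n$ independent $\mu_{S_t}$-random points
of $S_t$, and its image in $\PP^n$ is the curve through them.

Let $\mathcal U$ be the set of plurisubharmonic functions $u\not\equiv-\infty$ on $\CC^{n+1}$ with
$u(c\zeta)=u(\zeta)+\log|c|$. We normalize $dd^c$ so that $dd^c\log\|\zeta\|$ represents the
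hyperplane class. A potential of a current in $|e|$ is constant on the smooth fibers, by the maximum
principle. It descends, and then extends over the discriminant. So these potentials are exactly the
functions $u(\zeta)-\log\|\zeta\|$ with $u\in\mathcal U$.

Let $q_1\geq\dots\geq q_n$ be $n$ independent uniform points of $[0,1]$, arranged in decreasing
order. Set $n_l:=m_0+\dots+m_{l-1}$ and
\begin{equation}\label{eq-rho}
\rho:=(0,\ q_{n_1},\ q_{n_1}+q_{n_2},\ \dots,\ q_{n_1}+\dots+q_{n_k})\in\RR^{k+1}.
\end{equation}
The $n+1$ gaps cut out by the $q_j$ are uniformly distributed on the $n$-simplex. Hence
$(1-q_{n_1},q_{n_1}-q_{n_2},\dots,q_{n_k})$ has distribution $\nu_m$.

\begin{prop}\label{prop-limit}
There are uniformly bounded measurable maps $\rho_t:M_t\to\RR^{k+1}$, and measurable lifts
$\zeta:M_t\to\CC^{n+1}\setminus\{0\}$ of the support morphisms, with the following properties as
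$t\to0$.
\begin{enumerate}
\item The distribution of $\rho_t$ tends to that of $\rho$.
\item For $u\in\mathcal U$ there are admissible functions $F_{u,t}$ such that
$y^{-1}u(\zeta)-F_{u,t}(\rho_t)$ tends to $0$ in probability, uniformly in $u$. If
$u=\log|\zeta_i|$, with $i$ in the $l$-th block, then $F_{u,t}$ is the $l$-th coordinate.
\end{enumerate}
\end{prop}

\begin{proof}
Cover $E$ by finitely many charts as in (K1), with frames of $\LB$, and treat each assignment of the
$n$ random points to charts separately. Let $(x_j,z_j)$ be the coordinates of the points, numbered so
that $|x_1|\leq\dots\leq|x_n|$. Write $x_j=\exp(N_j)\chi_j$, with $N_j\in\ZZ$ and
$0\leq\log|\chi_j|<1$. By (K1), the distribution of $(-N_j/y)_j$ tends to that of $(q_j)_j$. With
probability tending to $1$, consecutive terms of the sequence $-y,N_1,\dots,N_n,0$ differ by at least
$\sqrt y$. We consider only such $N=(N_j)$, and set $\rho_t:=0$ elsewhere. Given $N$, the variables
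$(\chi,z)$ have a density which is bounded independently of $t$ and $N$.

At the $j$-th point we have $s_i=x_j^{a_i}(f_i(z_j)+o(1))$, where $f_i$ is the restriction to $E$ of
the section $s_i$ of $\LB_{a_i}$. Set
\[
\lambda_i(x):=\prod_{j=1}^ix_j^{a_{j-1}-a_j},\qquad 0\leq i\leq n.
\]
It depends only on the block of $i$. In the $(n+1)\times n$ matrix of values of the $s_i$, multiply row
$i$ by $\lambda_i(x)$ and divide column $j$ by $\lambda_j(x)x_j^{a_j}$. The entry $(i,j)$ becomes
$f_i(z_j)+o(1)$, multiplied by
\[
\prod_{j<l\leq i}(x_j/x_l)^{a_l-a_{l-1}}\quad\mbox{if } i\geq j,\qquad
\prod_{i<l\leq j}(x_l/x_j)^{a_l-a_{l-1}}\quad\mbox{if } i<j.
\]
So the matrix converges, uniformly in $N$, to the matrix $B(z)$ whose entry $(i,j)$ is $f_i(z_j)$ if
$a_i\in\{a_{j-1},a_j\}$, and is $0$ otherwise.

We compute the left kernel of $B(z)$ for general $z$. Given a row vector $\kappa$, let $g_l$ be the sum
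of the $\kappa_if_i$ over the $l$-th block. The $m_l-1$ columns $j$, for which both $j-1$ and $j$ lie in
that block, require $g_l(z_j)=0$. The $f_i$ in a block are linearly independent, so this determines
$g_l$ up to a scalar. The resulting map $E^{m_l-1}\dashrightarrow\PP^{m_l-1}$ has finite fibers, hence
is dominant. The remaining columns $j=n_l$ require $g_{l-1}(z_j)+g_l(z_j)=0$. The kernel is thus spanned
by one vector $\kappa(z)$, and each of its blocks is non-zero.

Set $\lambda_i^N:=\lambda_i(\exp N_1,\dots,\exp N_n)$. The point $[\zeta_i/\lambda_i^N]$ of $\PP^n$ is a
function $\Phi_{t,N}(\chi,z)$. We have shown that, off a proper analytic subset, the maps $\Phi_{t,N}$
converge locally uniformly to
\[
\Phi(\chi,z):=[\lambda_i(\chi)\kappa_i(z)].
\]
They are holomorphic, so their derivatives converge too. The variables $z$ move the blocks independently
in their projective spaces, and the variables $\chi_{n_l}$ rescale the blocks against one another. So
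$\Phi$ is generically a submersion. Given $\epsilon>0$, choose a compact set on which $\Phi$ is a
submersion and whose complement has conditional probability less than $\epsilon$. For small $t$, the map
$\Phi_{t,N}$ sends the conditional measure on this compact set to a measure on $\PP^n$ of density at most
$C_\epsilon$, where $C_\epsilon$ is independent of $t$ and $N$.

Normalize $\zeta$ by $\max_i|\zeta_i/\lambda_i^N|=1$. Let the $l$-th coordinate of $\rho_t$ be
$y^{-1}\log\lambda_i^N$, for $i$ in the $l$-th block. The $a_i$ jump by exactly $1$ at the indices $n_l$,
by Proposition \ref{prop-basis}, so the first assertion holds. Define the admissible function
\[
F_{u,t}(r):=y^{-1}\sup\{u(\zeta)\ :\ |\zeta_i|\leq\exp(yr_l)\ \mbox{for all $l$ and all $i$ in the
$l$-th block}\}.
\]
The function $u'(\zeta'):=u((\lambda_i^N\zeta'_i)_i)-yF_{u,t}(\rho_t)$ belongs to $\mathcal U$ and has
supremum $0$ on the unit polydisc. For such $u'$, the functions $u'(\zeta')-\log\max|\zeta'_i|$ form a
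bounded subset of $L^1(\PP^n)$, by the compactness of normalized quasi-plurisubharmonic functions. The
density bound now shows that $u(\zeta)-yF_{u,t}(\rho_t)$ is bounded in probability, uniformly in $u$.
Dividing by $y$ gives the second assertion.
\end{proof}

\section{Density of monodromy orbits}\label{sec-density}

Fix a connected component $\mathfrak M$ of the moduli space of marked pairs, whose markings are compatible
with the embedding $\Lambda\subset\tL$. Any other compatible marking belongs to $\mathfrak M$, possibly
after a change of sign. The monodromy group $\Gamma$ acts on $\mathfrak M$ and has finite index in
$O(\Lambda)$ \cite[Sec.~9]{M2}. We represent periods by points of the connected manifold
\[
\Omega:=\{\sigma\in\Lambda_\CC\ :\ (\sigma,\sigma)=0,\ (\sigma,\bar\sigma)=1\}.
\]
The real classes orthogonal to $\sigma$ form a space of signature $(1,20)$. The component $\mathfrak M$
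selects a positive cone in it, which varies continuously with $\sigma$ \cite[Sec.~4.3]{M1}. Denote by
$a\wedge b\in\mathfrak{so}(\Lambda_\CC)$ the map $c\mapsto(b,c)a-(a,c)b$.

\subsection{The class associated to a maximal isotropic sublattice}
Let $I\subset\Lambda$ be maximal isotropic. For $\sigma\in\Omega$, the kernel of
$(\sigma,\bullet):I_\RR\to\CC$ is isotropic in a space of signature $(1,20)$, so it is a line. Fix a volume
form on $I_\RR$, and let $\alpha_I(\sigma)\in I_\RR$ be the cross product of the real and imaginary parts
of $(\sigma,\bullet)$. It spans that line. As $\Omega$ is connected, we can choose the sign of the volume
form so that $\alpha_I(\sigma)$ always lies in the closure of the positive cone.

Choose a rational decomposition $\Lambda_\RR=(I_\RR\oplus I_\RR^*)\oplus W$, with $I_\RR^*$ isotropic and
$W$ negative definite. Let $H=SL(I_\RR)\ltimes R$, where $R$ is the unipotent group with Lie algebra
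$\mathfrak r:=(I_\RR\wedge W)\oplus\wedge^2I_\RR$. The map $\alpha_I$ is $H$-equivariant. Both groups are
defined over $\QQ$. So $\Gamma\cap R$ is cocompact in $R$, and $\Gamma\cap H$ maps onto a subgroup of
finite index in $SL(I)$.

\begin{lem}\label{lem-transitive}
The group $H$ acts transitively on $\Omega$. The group $R$ acts transitively on the set of periods with a
given restriction to $I$.
\end{lem}

\begin{proof}
Write the real and imaginary parts of $\sigma$ as $i_a+f_a+w_a$, $a=1,2$, with $i_a\in I_\RR$,
$f_a\in I_\RR^*$ and $w_a\in W$. The $f_a$ are linearly independent, and $SL(I_\RR)$ is transitive on such
pairs. An element of $R$ makes $w_1=w_2=0$. The equations of $\Omega$ then prescribe the numbers
$(i_a,f_b)+(i_b,f_a)$, and any two solutions $(i_1,i_2)$ differ by an element of $\exp(\wedge^2I_\RR)$.
\end{proof}

\subsection{Orbit closures}
We use Ratner's theorem in the following form \cite{R}, \cite[Prop.~3.2]{Sh}. If $G_0$ is a connected
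unipotent subgroup of $SO(\Lambda_\RR)$, then the closure of $\Gamma G_0$ contains a connected Lie subgroup
$G_1\supset G_0$ whose Lie algebra is defined over $\QQ$.

\begin{prop}\label{prop-orbit}
Let $\sigma\in\Omega$, and let $\alpha$ be a non-zero real isotropic class orthogonal to $\sigma$. Let
$\mathcal Z$ be the closure of the orbit $\Gamma(\sigma,\alpha)$ in $\Omega\times\Lambda_\RR$.
\begin{enumerate}
\item\label{orbit-1} If $I(\alpha)$ is not isotropic, then $\mathcal Z$ contains a point $(\sigma',0)$.
\item\label{orbit-2} If $I:=I(\alpha)$ is isotropic of rank $3$ and $\alpha=\alpha_I(\sigma)$, then
$\mathcal Z$ contains $(\sigma',\alpha_I(\sigma'))$ for every $\sigma'\in\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K\subset\Lambda_\RR$ be the subspace, of codimension $3$, orthogonal to $\sigma$ and $\alpha$. The
unipotent group $G_0:=\exp(\alpha\wedge K)$ fixes $(\sigma,\alpha)$. So $\mathcal Z$ contains
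$G_1(\sigma,\alpha)$, where the Lie algebra $\mathfrak g$ of $G_1$ is rational and contains $\alpha\wedge K$.
Then $\mathfrak g_\CC$ contains $\tau\alpha\wedge\tau K_\CC$ for every field automorphism $\tau$ of $\CC$.
The conjugates $\tau\alpha$ span $I(\alpha)_\CC$.

(\ref{orbit-1}) Some two conjugates of $\alpha$ are not orthogonal, so $(\alpha,\tau\alpha)\neq0$ for some
$\tau$. The space $K_\CC\cap\tau K_\CC$ has dimension at least $17>23/2$, so it contains a vector $c$ with
$(c,c)\neq0$. We have
\[
[\alpha\wedge c,\ \tau\alpha\wedge c]=-(c,c)\,\alpha\wedge\tau\alpha.
\]
Rescaling and taking the real part, we find $\alpha\wedge\beta\in\mathfrak g$, with $\beta$ real and
$(\alpha,\beta)=1$. Now $\exp(s\,\alpha\wedge\beta)$ sends $(\sigma,\alpha)$ to
\[
\big(\sigma+(\exp(s)-1)(\beta,\sigma)\alpha,\ \exp(s)\alpha\big).
\]
Let $s$ tend to $-\infty$.

(\ref{orbit-2}) Here $G_0\subset H$. By Lemma \ref{lem-transitive}, it suffices to show that the rational
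subalgebra $\mathfrak g':=\mathfrak g\cap\operatorname{Lie}H$ equals $\operatorname{Lie}H$. The space
$K\cap I^\perp$ has dimension $18$ and meets $I_\RR$ in a line. So it projects onto $W$, and $K$ maps onto
the annihilator of $\alpha$ in $I_\RR^*$.

Choose a basis of $I_\CC$ consisting of conjugates of $\alpha$. The image of $\mathfrak g'_\CC$ in
$\mathfrak{sl}(I_\CC)$ contains all the off-diagonal elementary matrices, so it is everything. The image of
$\mathfrak g'\cap\mathfrak r$ in $I_\RR\otimes W$ is rational and contains $\alpha\otimes W$, so it too is
everything. Finally, the brackets of elements of $I_\RR\wedge W$ span $\wedge^2I_\RR$.
\end{proof}

\subsection{The periods of the Lagrangian fibrations}\label{sec-periods}
Apply section \ref{sec-degeneration} to a reduced representative $w$ of the monodromy invariant of $I$. By
(K2), the sublattice $\ZZ e\oplus J$ of $H^2(M_t,\ZZ)$ has the same invariant. Lemma \ref{lem-triples}
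provides markings of the $M_t$, flat in $t$, which send it to $I$. We choose their sign so that the marked
pairs belong to $\mathfrak M$.

Let $\sigma_t\in\Omega$ be the period which is a positive multiple of the class of $\omega_t$. By (K1) and
(K2), the maps $\sqrt y\,(\sigma_t,\bullet):I_\RR\to\CC$ converge to a map $\phi$ with kernel $\RR e$. Hence,
after rescaling the volume form of $I_\RR$,
\begin{equation}\label{eq-ct}
\alpha_I(\sigma_t)=c_te,\qquad \lim_{t\to0}\,yc_t=1.
\end{equation}

\begin{prop}\label{prop-accumulate}
For every $\sigma\in\Omega$ there are $t_j\to0$ and $\gamma_j\in\Gamma$ such that
$\gamma_j(\sigma_{t_j},c_{t_j}e)$ tends to $(\sigma,\alpha_I(\sigma))$.
\end{prop}

\begin{proof}
The set of limits of such sequences is closed and $\Gamma$-invariant. By Proposition \ref{prop-orbit}
(\ref{orbit-2}), it suffices to find one limit $(\sigma,\alpha_I(\sigma))$ for which $\alpha_I(\sigma)$ lies
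in no rational plane.

Choose $g\in\Gamma\cap H$ which acts on $I$ as a positive power of the companion matrix of the irreducible
polynomial $T^3+T-1$. On $I_\RR$ it has a contracted eigenline, which lies in no rational plane. It also has
an invariant plane, which contains no rational line, and on which it is conjugate to $r>1$ times a rotation.
Along a subsequence, $r^{-j}g^j$ tends to an endomorphism $g_\infty$ of $I_\RR$ with this line as kernel and
this plane as image.

Choose $t_j$ so that the corresponding $y_j$ satisfy $r^{-j}\sqrt{y_j}\to1$. The restrictions to $I$ of the
periods $g^{-j}\sigma_{t_j}$ tend to $\phi\circ g_\infty$. The kernel of this map is the eigenline, since $e$
is not in the invariant plane. By Lemma \ref{lem-transitive}, each $g^{-j}\sigma_{t_j}$ is an $R$-translate of
the $j$-th term of a convergent sequence in $\Omega$. Since $\Gamma\cap R$ is cocompact, suitable
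$(\Gamma\cap R)$-translates have a convergent subsequence. Its limit $\sigma$ is as required, by the
equivariance of $\alpha_I$.
\end{proof}

\section{Nef isotropic classes and their currents}\label{sec-proof}

Let $u_0,\dots,u_r$ be potentials of currents in $|\alpha|$. Their {\em distribution} is the image of $\mu_X$
under the map $(u_0,\dots,u_r):X\to\RR^{r+1}/\RR\one$. Denote by $\cP_r(X,\alpha)$ the set of all such
distributions. It is independent of $\theta$ and invariant under translations. If $u_0,\dots,u_k$ have the same
distribution as the vector $\rho$ in \eqref{eq-rho}, then they form a frame of type $m$.

\begin{lem}\label{lem-semicontinuity}
Let $X_j$ and $X$ be marked manifolds in $\mathfrak M$, with periods $\sigma_j\to\sigma$. Let $\alpha_j$ be nef
classes on $X_j$ which tend to $\alpha$ in $\Lambda_\RR$. If $\lambda_j\in\cP_r(X_j,\alpha_j)$ converge weakly to a
probability measure $\lambda$, then $\lambda\in\cP_r(X,\alpha)$.
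\end{lem}

\begin{proof}
\underline{Step 1:} Assume that the $X_j$ are fibers of the Kuranishi family of $X$, tending to the central fiber
(compare \cite[Sec.~3]{SSV}). Trivialize the family differentiably. We can choose K\"ahler forms on $X_j$, and closed
$(1,1)$-forms $\theta_j$ in $\alpha_j$, which converge smoothly. The measures $\mu_{X_j}$ converge smoothly as well.

The Laplacians of the potentials are bounded below uniformly, so they have uniformly bounded total mass. By Green's
formula, the potentials of mean zero are bounded in $W^{1,1}$, and hence precompact in $L^1$. Any limit is a potential
of a current in $|\alpha|$. So, along a subsequence, translates of the $\lambda_j$ converge to a member of
$\cP_r(X,\alpha)$. This member is a translate of $\lambda$. Nefness was not used in this step.

\underline{Step 2:} In general, let $X_j'$ be the small deformation of $X$ with period $\sigma_j$. It suffices to show
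that $\cP_r(X_j,\alpha_j)\subset\cP_r(X'_j,\alpha_j)$. By the Global Torelli Theorem \cite{Ve}, the marked manifolds
$X_j$ and $X_j'$ are equal or inseparable. The identification of their second cohomology is thus induced by an effective
cycle $Z_0+\sum_{i>0}Z_i$ of dimension $2n$ in $X_j\times X'_j$. Here $Z_0$ is the graph of a bimeromorphic map $f$, and
the other components dominate neither factor (\cite[Theorem 4.3]{Hu}, see also \cite[Sec.~6]{M1}).

Let $i>0$. If the image of $Z_i$ in $X'_j$ has codimension at least $2$, then $(Z_i)_*\alpha_j=0$. If the image is a
divisor $D_i$, then $(Z_i)_*\alpha_j=d_i[D_i]$, where $d_i$ is the degree of $\alpha_j$ on a general fiber of
$Z_i\to D_i$. We have $d_i\geq0$, since $\alpha_j$ is nef on $X_j$. So $T\mapsto f_*T+\sum d_iD_i$ sends positive currents
of class $\alpha_j$ on $X_j$ to positive currents of class $\alpha_j$ on $X'_j$. The map $f$ is an isomorphism in
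codimension one and sends $\mu_{X_j}$ to $\mu_{X_j'}$. Differences of potentials, and their distributions, are therefore
preserved.
\end{proof}

A map between Euclidean spaces is called admissible if its components are. Admissible maps are closed under composition
and under locally uniform limits. They do not increase distances, either for the supremum norm or for the norm
$\max-\min$ on the quotients by $\RR\one$. Let $D\subset\RR^{k+1}/\RR\one$ be the support of the distribution of $\rho$.
It is a $k$-dimensional simplex. Let $\widetilde D$ be its inverse image in $\RR^{k+1}$.

\begin{lem}\label{lem-inverse}
Let $\Psi:\RR^{k+1}\to\RR^{k+1}$ be admissible, and assume that $\Psi(\rho)$ and $\rho$ have the same distribution modulo
$\RR\one$. Then there is an admissible map $\Xi$ such that $\Xi\circ\Psi$ is the identity on $\widetilde D$.
\end{lem}

\begin{proof}
The case $k=0$ is trivial, so let $k\geq1$. The map $\Psi$ sends the compact metric space $D$ onto itself and does not
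increase distances. Hence it is an isometry of $D$. The isometry group of $D$ is compact, so some sequence of positive
powers $\Psi^{j}$ tends to the identity of $D$. Along a subsequence, and after subtracting constant multiples of $\one$, the
maps $\Psi^{j-1}$ converge to an admissible map $\Xi$.

On $\widetilde D$ we then have $\Xi(\Psi(r))=r+g(r)\one$, for a continuous function $g$ which is invariant under translation
by $\RR\one$. Each component $r_l+g(r)$ is non-decreasing in each variable $r_i$. Taking $l\neq i$, we see that $g$ is
non-decreasing in $r_i$. Being invariant under $\RR\one$, it is locally constant on the interior of $\widetilde D$, and
hence constant. Subtract $g\one$ from $\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Choose a marking of $X$ in $\mathfrak M$, and let $\sigma$ be its period.

\underline{Step 1:} Assume that $I(\alpha)$ is not isotropic. By Proposition \ref{prop-orbit} (\ref{orbit-1}), there are
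$\gamma_j\in\Gamma$ with $\gamma_j(\sigma,\alpha)\to(\sigma',0)$. The period map is surjective \cite{Hu}, so $\sigma'$ is the
period of some $X'$ in $\mathfrak M$. Apply Lemma \ref{lem-semicontinuity} to copies of $X$ whose markings are changed by
$\gamma_j$. We get $\cP_1(X,\alpha)\subset\cP_1(X',0)$. The latter set consists of point masses. So any two potentials differ
by a constant, which proves part (\ref{main-1}).

\underline{Step 2:} Let $I$ be a maximal isotropic sublattice containing $I(\alpha)$, and use the notation of section
\ref{sec-periods}. The class $\alpha$ is a positive multiple of $\alpha_I(\sigma)$. The assertions are unchanged when $\alpha$
is rescaled, so we may assume that $\alpha=\alpha_I(\sigma)$.

Pick an index $i_l$ in each block. The distribution of the functions $c_t\log|\zeta_{i_l}|$, $0\leq l\leq k$, belongs to
$\cP_k(M_t,c_te)$. It tends to the distribution of $\rho$, by Proposition \ref{prop-limit} and \eqref{eq-ct}. Proposition
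\ref{prop-accumulate} and Lemma \ref{lem-semicontinuity} yield potentials $u_0,\dots,u_k$ on $X$ with the same distribution as
$\rho$. They form a frame of type $m(I)$. Together with Lemma \ref{lem-extension}, this proves part (\ref{main-3}).

\underline{Step 3:} Assume that $I(\alpha)=I$. We prove that the frame is complete. Let $u_{k+1}$ be a potential of any current
in $|\alpha|$, and let $\lambda$ be the distribution of $u_0,\dots,u_{k+1}$. By Proposition \ref{prop-orbit} (\ref{orbit-2}) and
Lemma \ref{lem-semicontinuity}, $\lambda$ belongs to $\cP_{k+1}(M_t,c_te)$ for every $t$. By Proposition \ref{prop-limit}, it is
therefore the distribution modulo $\RR\one$ of a vector
\[
yc_t\big(F_{0,t}(\rho_t),\dots,F_{k+1,t}(\rho_t)\big)+\epsilon_t,
\]
where the $F_{l,t}$ are admissible and $\epsilon_t\to0$ in probability.

Subtract a common constant so that $F_{0,t}(0)=0$. The $\rho_t$ are bounded and $\lambda$ is independent of $t$, so all the numbers
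$F_{l,t}(0)$ are bounded. By the Arzel\`a--Ascoli theorem, the $F_{l,t}$ converge along a sequence $t\to0$ to admissible functions
$F_l$. Hence $\lambda$ is the distribution of $(F_0(\rho),\dots,F_{k+1}(\rho))$.

Forgetting the last coordinate, we see that $\Psi:=(F_0,\dots,F_k)$ satisfies the hypothesis of Lemma \ref{lem-inverse}. Let $\Xi$ be
the map provided by that lemma, and set $F:=F_{k+1}\circ\Xi$. Then $F$ is admissible and $F_{k+1}=F\circ\Psi$ on $\widetilde D$. So
$\lambda$ is supported on the image of the graph of $F$. This graph is invariant under $\RR\one$, and we conclude that
\[
u_{k+1}=F(u_0,\dots,u_k)
\]
almost everywhere on $X$. This proves part (\ref{main-2}).
\end{proof}

\end{document}
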